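\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\cstar}{$\mathrm{C}^*$}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{theoreme}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
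\newtheorem{rem}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title[Mean dimension and $\CZ$-stability for Euclidean actions]{Mean dimension and $\CZ$-stability for actions of Euclidean motion groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider free minimal actions of $\IR^d$, and more generally of $\IR^d\rtimes K$ for a compact Lie group $K$, on compact metric spaces of arbitrary dimension. We prove the upper bound in the Phillips--Toms conjecture for such actions: two positive elements of the crossed product are Cuntz comparable as soon as their ranks per unit volume differ uniformly by more than half the mean dimension. If the mean dimension vanishes, we show that the crossed product is $\CZ$-stable and has nuclear dimension at most one. The main geometric tool is a contraction of weighted Voronoi cells, which assigns a large private region to every cell, including the degenerate ones.
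\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}
\noindent
The crossed product of a free minimal action of an amenable group on a compact metric space is separable, simple and nuclear, and it satisfies the UCT. Whether it is covered by the classification theory of \cstar-algebras thus depends only on whether it absorbs the Jiang--Su algebra $\CZ$. For infinite discrete groups acting on finite dimensional spaces, this is always so by a recent theorem of Glasner and Liu (see \cite{GL}). On infinite dimensional spaces it can fail, as Giol and Kerr have shown (see \cite{GK}). Phillips and Toms conjectured that the failure is measured by the mean dimension of \cite{LW}, in the sense that the radius of comparison of the crossed product is half the mean dimension of the action.

For discrete abelian groups, much of this picture has been confirmed. Elliott and Niu proved that minimal homeomorphisms of mean dimension zero have $\CZ$-stable crossed products (see \cite{EN}). Niu extended this to $\IZ^d$ and established the conjectured upper bound (see \cite{Niu1,Niu2,Niu3}), and Naryshkin treated all countable abelian groups (see \cite{Nar}). The lower bound for $\IZ$ was obtained in \cite{OAI}; see also \cite{EN2}.

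Less is known about continuous groups, although they are the natural setting for tiling spaces and laminations. Hirshberg, Szab\'o, Winter and Wu proved finite nuclear dimension for free flows (see \cite{HSWW}), and Enstad, Favre and Raum did so for Lie groups of polynomial growth (see \cite{EFR}). Both results assume that the space has finite covering dimension. The purpose of this paper is to replace this assumption by one on mean dimension for the groups $\IR^d$ and $\IR^d\rtimes K$. The case $K=O(d)$ corresponds, by way of the frame bundle, to laminations with Euclidean leaves.

The problem does not reduce to the discrete one. A continuous action need not have a compact open transversal, and the return times to a local transversal vary continuously. The main difficulty concerns the part of the space that is left over by Rokhlin towers. It is small in measure, but has to be shown small in the Cuntz semigroup, without any bound on the number of tiles that meet at a point.

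In the first section, we fix notation and relate Cuntz comparison in the crossed product to Cuntz comparison over a transversal.

In the second section, we study the weighted Voronoi cells of a transversal. Their use in dynamics is due to Lightwood \cite{Lig} and to Gutman, Lindenstrauss and Tsukamoto \cite{GLT}. We show that the cells move far apart when each of them is contracted towards its site, and we construct towers with cubical shapes.

In the third section, we use the contraction to prove that a set of small measure is absorbed by any given non-zero positive element. This plays the role of Niu's Cuntz comparison of open sets.

In the fourth section, we prove the comparison theorem. The division into a tower part and a remainder follows \cite{Niu1}.

In the fifth section, we assume mean dimension zero and construct approximately central matrix cones of large trace. The last section combines these ingredients and yields the following result. Here $d_\mu$ is the dimension function associated with an invariant probability measure $\mu$.

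\begin{theoreme}
Let $d\geq1$, let $K$ be a compact Lie group acting orthogonally on $\IR^d$, and let $G=\IR^d\rtimes K$ act freely and minimally on a compact metric space $X$.
\begin{itemize}
\item[(1)] Let $s>\frac12\mdim(X,G)$. If $a,b$ are positive elements of $(C(X)\rtimes G)\otimes\CK$ with $d_\mu(a)+s\leq d_\mu(b)$ for all $\mu$, then $a\precsim b$.
\item[(2)] If $\mdim(X,G)=0$, then $C(X)\rtimes G$ is $\CZ$-stable and has nuclear dimension at most one.
\end{itemize}
\end{theoreme}

\section{Preliminaries and induction from transversals}

\begin{nota}
The following conventions are used in all sections.
\begin{itemize}
\item $G=\IR^d\rtimes K$ acts freely and minimally on a compact metric space $(X,\varrho)$. The set of invariant probability measures is $\CM$. For $t\in\IR^d\subset G$ we write $x+t$ instead of $tx$.
\item Every $g\in G$ is uniquely a product $g=kt$ with $k\in K$ and $t\in\IR^d$. We put $p(g)=t$ and let $\bar g$ be the isometry $s\mapsto t+k^{-1}(s)$ of $\IR^d$. Then $p(hg)=\bar g(p(h))$, and in particular $|p(hg)-p(g)|=|p(h)|$.
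\item $|E|$ is Lebesgue measure for $E\subset\IR^d$, and the bi-invariant Haar measure $dk\,dt$ for $E\subset G$, where $K$ has mass one.
\item $B_r\subset\IR^d$ is the closed ball of radius $r$ around $0$, and $Q_R=(0,R)^d$.
\item $H=L^2(G,\ell^2)$ and $(U_g\xi)(h)=\xi(hg^{-1})$. For an operator $T$ we write $T^g=U_gTU_g^*$, so that $(T^h)^g=T^{hg}$.
\item Functions on $\IR^d$ act on $H$ by multiplication via $p$, so that $(1_E)^g=1_{\bar g(E)}$. An operator $T$ is \emph{supported in} $E\subset\IR^d$ if $T=1_ET1_E$.
\item $A=(C(X)\rtimes G)\otimes\CK(\ell^2)$. A \emph{cone} is a completely positive contractive order zero map defined on a matrix algebra.
\end{itemize}
If $K$ is trivial, then $p$ is the identity and $\bar g$ is translation by $g$. All ideas are visible in this case.
\end{nota}

Let $\CA\subset A$ be the dense $*$-subalgebra of compactly supported continuous functions $a\colon X\times G\to M_n\subset\CK(\ell^2)$, with $n$ arbitrary. The orbit representations on $H$ are given by
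\[
(\pi_x(a)\xi)(g)=\int_G a(gx,h)\xi(hg)\,dh,\qquad (\pi_x(f)\xi)(g)=f(gx)\xi(g)
\]
for $a\in\CA$ and $f\in C(X)\subset M(A)$. They determine the norm of $A$, depend strongly continuously on $x$, and satisfy $\pi_{gx}(a)^g=\pi_x(a)$. We say that $a\in\CA$ has \emph{propagation} at most $\ell$ if $a(x,h)=0$ for $|p(h)|>\ell$. For $a\in\CA$ and bounded Borel $E$, the maps $x\mapsto1_E\pi_x(a)$ and $x\mapsto\pi_x(a)1_E$ are continuous in Hilbert--Schmidt norm.

The algebra $A$ is separable, nuclear and simple (see \cite{Wil}). It is not elementary, because there is more than one orbit and different orbits give inequivalent irreducible representations.

Every $\mu\in\CM$ defines a faithful lower semicontinuous trace
\begin{equation}\label{trace}
\tau_\mu(a)=\frac1{|E|}\int_X\Tr(1_E\pi_x(a)1_E)\,d\mu(x),\qquad a\in A_+,
\end{equation}
where $E$ is any ball or cube. We put $d_\mu(a)=\lim_n\tau_\mu(a^{1/n})$. Both quantities are lower semicontinuous in $\mu$. If $a=cc^*$ with $c\in\CA$, then
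\begin{equation}\label{localtrace}
\Tr(1_E\pi_x(a)1_E)=\int_{p^{-1}(E)}\tr a(gx,e)\,dg\leq C|E|,
\end{equation}
where $C$ depends only on $c$.

\begin{defi}[cf.\ \cite{LW}]
Let $\varrho_R(x,y)=\max\{\varrho(gx,gy)\mid p(g)\in[0,R]^d\}$. Let $W(\eps,R)$ be the least multiplicity of a finite open cover of $X$ by sets of $\varrho_R$-diameter less than $\eps$. The mean dimension of the action is
\[
\mdim(X,G)=\sup_{\eps>0}\ \limsup_{R\to\infty}\ R^{-d}\,W(\eps,R).
\]
By uniform continuity, it equals the mean dimension of the restriction to $\IZ^d$.
\end{defi}

\begin{rem}[see {\cite[Section 1]{Phi}}]\label{cuntz}
In any \cstar-algebra we have $(c^*c-\lambda)_+\sim(cc^*-\lambda)_+$ for $\lambda\geq0$. If $a,b\geq0$ and $a\leq b+\lambda1$, then $(a-\lambda)_+\precsim b$. It follows that
\[
(a+b-\lambda-\lambda')_+\precsim(a-\lambda)_+\oplus(b-\lambda')_+,
\]
and that $\|a-b\|\leq\lambda'$ implies $(a-\lambda-\lambda')_+\precsim(b-\lambda)_+$.
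\end{rem}

We need two comparison results for matrix valued functions. The first one involves the dimension of the base space, and the second one does not.

\begin{theorem}[Toms, see \cite{Toms}]\label{toms}
Let $P$ be a finite simplicial complex and $a,b\in C(P,M_n)_+$. If $\rank a(\xi)+\frac12\dim P\leq\rank b(\xi)$ for all $\xi\in P$, then $a\precsim b$.
\end{theorem}

\begin{lemma}[compare to \cite{Niu1,Niu2}]\label{diagonal}
Let $S$ be a locally compact Hausdorff space and let $\psi_1,\dots,\psi_n,\theta_1,\dots,\theta_n\in C_0(S)_+$. Suppose that
\[
\#\{i\mid\psi_i(y)>0\}\leq\#\{j\mid\theta_j(y)>0\}\quad\text{for all }y\in S.
\]
Then $\diag(\psi_i)\precsim\diag(\theta_j)$ in $C_0(S,M_n)$.
\end{lemma}
\begin{proof}
Call these elements $\psi$ and $\theta$. Let $Z\in M_n$ be a matrix all of whose square submatrices are invertible. By assumption, $\theta(y)Z\psi(y)$ and $\psi(y)$ have the same kernel for every $y$. So $\psi Z^*\theta^2Z\psi$ and $\psi$ are annihilated by the same pure states, and hence generate the same hereditary subalgebra. Thus $\psi\sim\psi Z^*\theta^2Z\psi\precsim\theta$.
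\end{proof}

\begin{defi}
Let $\rho>0$. A non-empty locally compact set $S\subset X$ is a \emph{$\rho$-transversal} if
\begin{itemize}
\item the action map $O\times S\to X$ is an open embedding for some open neighbourhood $O$ of $e\in G$;
\item $y,hy\in S$ and $h\neq e$ imply $|p(h)|\geq\rho$.
\end{itemize}
We write $P(x)=\{g\in G\mid gx\in S\}$. The points $p(g)$ for $g\in P(x)$ are $\rho$-separated.
\end{defi}

The first condition says that $(y,g)\mapsto g^{-1}y$ is a local homeomorphism $S\times G\to X$. In particular, $x\mapsto\sum_{g\in P(x)}F(gx,g)$ is continuous whenever $F$ is continuous with compact support on $S\times G$. The next statement is well known, and we recall the argument.

\begin{lemma}\label{transversal}
For every $\rho>0$, every point $x_0\in X$ lies in a $\rho$-transversal.
\end{lemma}
\begin{proof}
By freeness, there is a continuous map $F_0$ from $X$ to the Lie algebra of $G$ with $F_0(gx_0)=\log g$ for $g$ near $e$. Put $F(x)=\int\psi(u)F_0(ux)\,du$, where $\psi$ is a smooth probability density concentrated near $e$. Then $F(gx)$ is smooth in $g$, with a derivative that is jointly continuous in $(g,x)$ and invertible at $(e,x_0)$. The implicit function theorem provides open sets $O_1\ni e$ and $N\ni x_0$ such that each $x\in N$ has a unique $\gamma(x)\in O_1$ with $F(\gamma(x)x)=F(x_0)$, and $\gamma$ is continuous.

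Choose an open symmetric set $O$ with $e\in O\subset O_1$ and an open set $N_0\ni x_0$ with $ON_0\subset N$. Let $S=\{y\in N_0\mid F(y)=F(x_0)\}$. We have $\gamma(gy)=g^{-1}$ on $O\times S$, so $O\times S$ is mapped homeomorphically onto the open set $\{x\in N\mid\gamma(x)\in O,\ \gamma(x)x\in N_0\}$. Since $p^{-1}(B_\rho)\setminus O$ is compact and the action is free, the second condition holds after shrinking $N_0$.
\end{proof}

\begin{defi}
Let $S$ be a $\rho$-transversal. Let $\CC$ be the algebra of compactly supported continuous maps $S\to\CK(H)$ whose values are supported in a common bounded subset of $\IR^d$. For $c\in\CC$, define $\Ind(c)\in A$ by
\[
\pi_x(\Ind(c))=\sum_{g\in P(x)}c(gx)^g.
\]
We call $c$ \emph{disjoint} if, for every $x$, these summands are supported in pairwise disjoint sets.
\end{defi}

To see that $\Ind(c)$ exists, note that the supports of the summands have bounded overlap. So the norm of the sum is at most $\|c\|$ times a constant that depends only on $\rho$ and on the bounded set. If $c$ is the product of a function in $C_c(S)$ with a rank one operator given by vectors in $C_c(G,\IC^n)$, then the sum comes from an element of $\CA$. The general case follows by linearity and approximation.

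\begin{lemma}\label{induction}
Let $c,c'\in\CC$ be positive, with $c\precsim c'$ in $C_0(S,\CK(H))$. If $c'$ is disjoint, then $\Ind(c)\precsim\Ind(c')$ in $A$.
\end{lemma}
\begin{proof}
Let $V$ be an isometry of $H$ onto $1_{B_{\rho/3}}H$. The operators $V^g$ for $g\in P(x)$ have orthogonal ranges. Hence $\Phi(c)=\Ind(VcV^*)$ extends to a $*$-homomorphism $C_0(S,\CK(H))\to A$, and $z=\Ind(Vc^{1/2})$ satisfies $z^*z=\Ind(c)$. If the supports of the operators $c(gx)^g$ have overlap at most $N$, then
\[
\|\pi_x(z^*)\xi\|^2=\Bigl\|\sum_{g}(c(gx)^{1/2}V^*)^g\xi\Bigr\|^2\leq N\langle\pi_x(\Phi(c))\xi,\xi\rangle .
\]
So $zz^*\leq N\Phi(c)$. If $c$ is disjoint, the same computation gives $zz^*=\Phi(c)$. Altogether, $\Ind(c)\precsim\Phi(c)\precsim\Phi(c')\sim\Ind(c')$.
\end{proof}

\section{Voronoi cells and towers}
\noindent
In this section, we fix $\rho\geq3$, a $\rho$-transversal $S$, and a function $w\colon S\to(0,\infty]$ such that $1/w$ is a non-zero element of $C_c(S)$. These data define a power diagram (see \cite{Aur}) on every orbit.

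\begin{defi}
For $x\in X$ and $g\in P(x)$, let
\[
q_g(t)=|t-p(g)|^2+w(gx),\qquad t\in\IR^d.
\]
For $y\in S$, we use these functions with $x=y$ to define the \emph{margin}
\[
\sigma(y,t)=\min_{g\in P(y)\setminus\{e\}}q_g(t)-q_e(t)\ \in[-\infty,\infty).
\]
\end{defi}

By minimality and compactness, there is $M$ such that for all $x$ and $t$, at least two elements $g\in P(x)$ satisfy $q_g(t)\leq M$. It follows that $\sigma$ is continuous and that $\{\sigma\geq-2\}$ is compact in $S\times\IR^d$. Since $P(gx)=P(x)g^{-1}$, we have
\begin{equation}\label{margin}
\sigma(gx,\bar g^{-1}(t))=\min_{g'\in P(x)\setminus\{g\}}q_{g'}(t)-q_g(t)\quad\text{for }g\in P(x).
\end{equation}
If $q_g$ and $q_{g'}$ are finite, then $q_g-q_{g'}$ is affine with gradient $2(p(g')-p(g))$.

The cell of $y$ is the set where $\sigma(y,\cdot)\geq0$. It may be very thin, and it need not contain its site $0$. Homotheties of such cells are also used in \cite{GLT} and \cite{Niu2}. We need the following form of this idea, which applies to slightly enlarged cells.

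\begin{lemma}\label{contraction}
Let $g\neq g'$ in $P(x)$. If $\sigma(gx,t)\geq-2$ and $\sigma(g'x,t')\geq-2$, then
\[
|\bar g(t/2)-\bar g'(t'/2)|\geq\rho/3.
\]
\end{lemma}
\begin{proof}
Put $s=\bar g(t)$, $s'=\bar g'(t')$ and $v=p(g)-p(g')$. By \eqref{margin}, we have $q_g(s)\leq q_{g'}(s)+2$ and $q_{g'}(s')\leq q_g(s')+2$. Adding these inequalities gives $\langle s-s',v\rangle\geq-2$. The vector in question is $\frac12(s-s'+v)$. Its inner product with $v/|v|$ is at least $\frac12(|v|-2/|v|)\geq\frac12(\rho-2/\rho)\geq\rho/3$.
\end{proof}

The boundaries of the cells occupy little space. This corresponds to the main estimate on Voronoi tilings in \cite{GLT}; we derive it from a second difference identity.

\begin{lemma}\label{fat}
For $r>0$, let $F_r$ be the set of all $x\in X$ for which some $g\in P(x)$ satisfies $q_g<q_{g'}$ on $B_r$ for all $g'\in P(x)\setminus\{g\}$. Then $\mu(X\setminus F_r)\leq4d^2r/\rho$ for all $\mu\in\CM$.
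\end{lemma}
\begin{proof}
The set $F_r$ is open, the function $u(x)=\min_gq_g(0)$ is continuous, and $u(x+t)=\min_gq_g(t)$. Let $s=2r\sqrt d$, let $e_1,\dots,e_d$ be the standard basis, and put
\[
L(x)=2ds^2+\sum_{i,\pm}\bigl(u(x)-u(x\pm se_i)\bigr).
\]
By invariance, $\int L\,d\mu=2ds^2=8d^2r^2$. Given $x$, choose $g$ with $q_g(0)=u(x)$. The function $v(t)=q_g(t)-u(x+t)$ is non-negative, and $L(x)=\sum_{i,\pm}v(\pm se_i)$. In particular, $L\geq0$.

If $x\notin F_r$, there are $g'\neq g$ and $t'\in B_r$ with $q_{g'}(t')\leq q_g(t')$. Then
\[
v(t)\geq q_g(t)-q_{g'}(t)\geq2\langle p(g')-p(g),t-t'\rangle .
\]
For a suitable $t=\pm se_i$, the right side is at least $2\rho(s/\sqrt d-r)=2\rho r$. So $L\geq2\rho r$ outside $F_r$, which proves the claim.
\end{proof}

\begin{defi}\label{towerdef}
An \emph{$R$-tower} consists of a transversal $S$ and functions $\theta_j\in C_c(S,[0,1])$ for $j\in R\IZ^d$, all but finitely many zero, with the following property. For each $x\in X$, the cubes
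\[
\bar g(j+Q_R)\qquad\text{with } g\in P(x),\ \theta_j(gx)>0
\]
are pairwise disjoint. We call them the cubes at $x$, and we call $\theta_j(gx)$ the weight of the cube. For a continuous map $F\colon X\to\CK(H)$ with values supported in $Q_R$, we put
\[
\Theta(F)=\Ind\Bigl(y\mapsto\sum_j\theta_j(y)F(y+j)^j\Bigr).
\]
\end{defi}

Thus $\pi_x(\Theta(F))$ is the orthogonal sum of the operators $\theta_j(gx)F(jgx)^{jg}$. So $\Theta$ is a completely positive contractive order zero map. By \ref{induction}, $F\precsim F'$ implies $\Theta(F)\precsim\Theta(F')$.

\begin{prop}\label{tower}
Let $R>2\lambda\geq0$ and $\gamma>0$. There is an $R$-tower and a $K$-invariant open set $D\subset X$ such that
\begin{itemize}
\item for every $x\in D$, the ball $B_\lambda$ is contained in a cube at $x$ of weight one;
\item $\mu(D)>(1-2\lambda/R)^d-\gamma$ for all $\mu\in\CM$.
\end{itemize}
\end{prop}
\begin{proof}
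Put $r=R\sqrt d+1$. Choose $\rho\geq3$ with $4d^2r/\rho<\gamma$, and choose $S$ and $w$ using \ref{transversal}. Let $m_j(y)$ be the minimum of $\sigma(y,\cdot)$ on $j+[0,R]^d$ and put $\theta_j=\min(1,\max(0,m_j))$. On a cube $\bar g(j+Q_R)$ of positive weight, $q_g$ is strictly smaller than every other $q_{g'}$. So these cubes are disjoint.

Call the cube \emph{full} if $m_j(gx)>1$. Let $D(\lambda)$ be the set of all $x$ such that $B_\lambda$ lies in a full cube at $x$. It is open and $K$-invariant. The cubes at $x+t$ are the cubes at $x$ translated by $-t$. Averaging over large balls in each orbit therefore gives
\[
\mu(D(\lambda))=(1-2\lambda/R)^d\,\mu(D(0)).
\]
Now let $x\in F_r$, with $g$ as in \ref{fat}. The finite differences $q_{g'}-q_g$ are positive on $B_r$ and have slope at least $2\rho$. So they are at least $2\rho$ on $B_{r-1}$, and $0$ lies in the closure of a full cube. The faces of the cubes are Lebesgue null in every orbit, hence $\mu(D(0))\geq\mu(F_r)>1-\gamma$. We take $D=D(\lambda)$.
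\end{proof}

\section{Absorption of small sets}
\noindent
We now show that the remainder of a tower is small in the Cuntz semigroup. Over an infinite dimensional space, a positive element of large rank need not dominate a trivial line bundle. So we first exhibit a supply of trivial lines under a given element of $A$.

\begin{lemma}\label{lines}
Let $b\in A_+$ have norm one. There is $N\geq1$ and a continuous map $\zeta$ from $X$ to the unit vectors of $1_{B_{N/2}}H$ with the following property. If $x\in X$ and $(g_i)$ is a family in $G$ with $|p(g_i)-p(g_{i'})|\geq N$ for $i\neq i'$, then
\[
\langle\pi_x(b)\xi,\xi\rangle\geq\tfrac12\|\xi\|^2
\]
for all $\xi$ in the closed span of the vectors $U_{g_i}\zeta(g_ix)$.
\end{lemma}
\begin{proof}
Choose a self-adjoint $b'\in\CA$ with $\|b-b'\|<\frac18$. There are $\ell\geq1$, a point $x_0$ and a unit vector $\xi_0\in1_{B_\ell}H$ such that $b'$ has propagation at most $\ell$ and $\langle\pi_{x_0}(b')\xi_0,\xi_0\rangle>\frac34$. Let $T$ be a $4\ell$-transversal through $x_0$, so small that this inequality holds at all points of $T$. Pick $0\neq\psi\in C_c(T)_+$. By minimality, there is $L$ such that
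\[
\sum_{g:\,gx\in T}\psi(gx)\,(L-|p(g)|)_+\,U_g\xi_0
\]
is non-zero for all $x$. Let $\zeta(x)$ be the normalization of this vector. It depends continuously on $x$ and is supported in $B_{L+\ell}$. The supports of the summands are more than $\ell$ apart, and $\langle\pi_x(b')U_g\xi_0,U_g\xi_0\rangle=\langle\pi_{gx}(b')\xi_0,\xi_0\rangle$. Hence $\langle\pi_x(b')\zeta(x),\zeta(x)\rangle>\frac34$ for all $x$.

Put $N=2L+4\ell$. The same reasoning, applied to the vectors $U_{g_i}\zeta(g_ix)$, gives $\langle\pi_x(b')\xi,\xi\rangle\geq\frac34\|\xi\|^2$ on their closed span.
\end{proof}

\begin{prop}\label{absorption}
Let $c\in\CA$, $\eps>0$ and $0\neq b\in A_+$. There is $\delta>0$ with the following property. Let $Y\subset X$ be a $K$-invariant closed set with $\mu(Y)<\delta$ for all $\mu\in\CM$. Let $f\in C(X,[0,1])$ be $K$-invariant, with $x+B_1\subset Y$ whenever $f(x)>0$. Then
\[
(c^*fc-\eps)_+\precsim b.
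\]
\end{prop}
\begin{proof}
Assume $\|b\|=1$ and take $N$ and $\zeta$ from \ref{lines}. Suppose that $c$ has values in $M_n$ and propagation at most $\ell$. Consider the bounded operators
\[
T_g(x)\colon H\to\IC^n,\qquad\xi\mapsto(\pi_x(c)\xi)(g).
\]
They are norm continuous in $(g,x)$ and satisfy $T_{hg}(x)=T_h(gx)U_g^*$. Choose $\gamma>0$ with $2\gamma^2|B_{\ell+1}|\leq\eps$. By compactness of $X$, there is a compact symmetric neighbourhood $\Omega\subset p^{-1}(B_{1/2})$ of $e$ such that
\begin{equation}\label{sampling}
\|T_{uh}(x)\xi-T_h(x)\xi\|\leq\gamma\|1_{p(h)+B_{\ell+1}}\xi\|
\end{equation}
for all $u\in\Omega$, $h\in G$, $x\in X$ and $\xi\in H$. Let $Z\subset G$ be a maximal set with $z'\notin\Omega z$ for distinct $z,z'\in Z$. Then $\Omega Z=G$. If $\Omega_0$ is an open symmetric neighbourhood of $e$ with $\Omega_0^2\subset\Omega$, then the sets $\Omega_0z$ are pairwise disjoint. We put
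\[
\delta=\frac{|\Omega_0|}{n(2N)^d}.
\]

Now let $Y$ and $f$ be given. As $r\to\infty$, all weak$^*$ limits of orbit averages over $p^{-1}(B_r)$ belong to $\CM$. Since $Y$ is closed and $K$-invariant, there is $r$ with $|\{t\in B_r\mid x+t\in Y\}|\leq\delta|B_r|$ for all $x$. Integrating over the centres in $E+B_r$ yields
\begin{equation}\label{density}
|\{t\in E\mid x+t\in Y\}|\leq\delta\,|E+B_r|\quad\text{for all open }E\subset\IR^d.
\end{equation}
Choose $\rho\geq12N$ with $\rho/4-2N\sqrt d\geq r+1$. Let $S$, $w$ and $\sigma$ be as in Section 2, and put $V(y)=\{t\mid\sigma(y,t)>-1\}$ for $y\in S$.

\emph{Step 1: An element above $c^*fc$.} For $z\in Z$ and $y\in S$, let
\[
\psi_z(y)=\max_{h\in\Omega z}\ f(hy)\,\bigl(1+\sigma(y,p(h))\bigr)_+ .
\]
These functions lie in $C_c(S)$, and all but finitely many vanish. Define $m\in\CC$ by
\[
m(y)=2|\Omega|\sum_z\psi_z(y)\,T_z(y)^*T_z(y).
\]
Fix $x\in X$ and $\xi\in H$. Given $h\in G$, choose $g\in P(x)$ minimizing $q_g(p(h))$, and then $z\in Z$ with $h\in\Omega zg$. By \eqref{margin}, we have $f(hx)\leq\psi_z(gx)$. With \eqref{sampling}, this gives
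\begin{align*}
f(hx)\|T_h(x)\xi\|^2\leq{}&2\sum_{g\in P(x)}\sum_{z\in Z}1_{\Omega zg}(h)\,\psi_z(gx)\|T_{zg}(x)\xi\|^2\\
&+2\gamma^2\|1_{p(h)+B_{\ell+1}}\xi\|^2.
\end{align*}
Integrating over $h$, we get $c^*fc\leq\Ind(m)+\eps1$. Hence $(c^*fc-\eps)_+\precsim\Ind(m)$. Moreover, $m\precsim\diag(\psi_z)\otimes1_n$ over $S$.

If $\psi_z(y)>0$, then some $h\in\Omega z$ satisfies $p(h)\in V(y)$ and $f(y+p(h))>0$. We have $p(\Omega_0z)\subset p(h)+B_1$, and this ball lies in $\{t\in V(y)+B_1\mid y+t\in Y\}$. As the sets $\Omega_0z$ are disjoint, \eqref{density} implies
\begin{equation}\label{sources}
n\cdot\#\{z\mid\psi_z(y)>0\}\leq(2N)^{-d}\,|V(y)+B_{r+1}|.
\end{equation}

\emph{Step 2: An element below $b$.} For $j\in N\IZ^d$ and $y\in S$, let
\[
\vartheta_j(y)=\max_{t\in2j+B_{\rho/4}}\bigl(2+\sigma(y,t)\bigr)_+ .
\]
Again these functions lie in $C_c(S)$, and all but finitely many vanish. Let $e_j(y)$ be the projection onto the vector $U_j\zeta(y+j)$, and put $m'=\sum_j\vartheta_je_j\in\CC$. These vectors are orthonormal and continuous in $y$, so $m'\sim\diag(\vartheta_j)$ over $S$.

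Fix $x$, and consider the points $p(jg)=\bar g(j)$ with $g\in P(x)$ and $\vartheta_j(gx)>0$. For a fixed $g$ they are $N$-separated. For different $g$, they have distance at least $\rho/3-2\cdot\rho/8\geq N$ by \ref{contraction}. So $m'$ is disjoint, and \ref{lines} applies to the range of $\pi_x(v)$, where $v=\Ind(m')$. It follows that $vbv\geq\frac12v^2$, and therefore $\Ind(m')\precsim b$.

We have $\vartheta_j(y)>0$ whenever $2j\in V(y)+B_{\rho/4}$. The cubes $2j+[0,2N]^d$ for these $j$ cover $V(y)+B_{r+1}$, by the choice of $\rho$. Hence
\begin{equation}\label{targets}
\#\{j\mid\vartheta_j(y)>0\}\geq(2N)^{-d}\,|V(y)+B_{r+1}|.
\end{equation}

\emph{Step 3: Conclusion.} By \eqref{sources}, \eqref{targets} and \ref{diagonal}, we have $m\precsim m'$ in $C_0(S,\CK(H))$. Now \ref{induction} gives
\[
(c^*fc-\eps)_+\precsim\Ind(m)\precsim\Ind(m')\precsim b.\qedhere
\]
\end{proof}

\section{The comparison theorem}
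\noindent
To compare two elements on a tower, we have to convert traces into ranks on a single large cube. This is done by the usual Szeg\H{o} type argument.

\begin{nota}\label{compression}
For $\ell>0$ and $R>0$, let
\[
\chi_R(t)=\min\bigl(1,(\dist(t,\IR^d\setminus Q_R)-\ell)_+\bigr).
\]
For $a\in\CA$, define $a_R\in C(X,\CK(H))$ by $a_R(x)=\chi_R\pi_x(a)\chi_R$. The number $\ell$ will be fixed in each application.
\end{nota}

\begin{lemma}\label{szego}
Let $a=cc^*$ with $c\in\CA$, and let $f\colon[0,\infty)\to[0,1]$ be continuous and zero near $0$. For every $\gamma>0$ there is $F\in C(X,\IR)$ such that
\[
\Bigl|\tau_\mu(f(a))-\int F\,d\mu\Bigr|\leq\gamma
\quad\text{and}\quad
\Bigl|\Tr f(a_R(x))-\int_{p^{-1}(Q_R)}F(gx)\,dg\Bigr|\leq2\gamma R^d
\]
for all $\mu\in\CM$, all $x\in X$ and all sufficiently large $R$. In particular, $\tau_\mu(f(a))$ is finite and continuous in $\mu$.
\end{lemma}
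\begin{proof}
Let $C>0$ be as in \eqref{localtrace}, so that $\tau_\mu(a)\leq C$ and $\Tr a_R(x)\leq CR^d$. Choose a real polynomial $q$ with $|f(\lambda)-q(\lambda)|\leq\gamma\lambda/C$ on $[0,\|a\|]$. Then $q(0)=0$, so $q(a)\in\CA$. Replacing $f$ by $q$ changes the two traces by at most $\gamma$ and $\gamma R^d$, respectively. Let $F(x)=\tr q(a)(x,e)$, so that $\tau_\mu(q(a))=\int F\,d\mu$.

For $i\geq1$, the trace of $a_R(x)^i$ is the integral over $g\in G$ of the matrix trace of its continuous kernel at $(g,g)$. This integrand is bounded independently of $x$ and $R$, and it vanishes if $p(g)\notin Q_R$. By finite propagation, it equals $\tr a^i(gx,e)$ if $p(g)\in Q_R$ is farther than some constant from $\partial Q_R$. So $\Tr q(a_R(x))$ differs from $\int_{p^{-1}(Q_R)}F(gx)\,dg$ by $O(R^{d-1})$, uniformly in $x$.
\end{proof}

\begin{lemma}\label{cubes}
Let $a,b\in\CA$ be positive, let $\eps,\eta>0$ and $s>\frac12\mdim(X,G)$. Suppose that
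\[
\rank(a_R(x)-2\eps)_++sR^d\leq\rank(b_R(x)-3\eta)_+
\]
for all $x$ and all large $R$. Then $(a_R-3\eps)_+\precsim(b_R-2\eta)_+$ in $C(X,\CK(H))$ for all large $R$.
\end{lemma}
\begin{proof}
Put $\gamma=\frac12\min(\eps,\eta)$. By the Schur test, there is $\eps_0>0$, independent of $R$, such that $a_R$ and $b_R$ vary by less than $\gamma/2$ on every set of $\varrho_R$-diameter less than $\eps_0$. For large $R$, there is a finite open cover $(O_i)$ by such sets whose multiplicity is at most $2sR^d$. Choose positive operators $\alpha_i,\beta_i$ in a common finite dimensional corner of $\CK(H)$ that are within $\gamma$ of $a_R$ and $b_R$, respectively, on all of $O_i$.

Let $P$ be the nerve of the cover, and let $\nu\colon X\to P$ be given by a subordinate partition of unity. Extend $(\alpha_i)$ and $(\beta_i)$ affinely to maps $\alpha,\beta$ on $P$. If $\xi$ lies in a simplex and $x$ is a common point of the corresponding sets $O_i$, then $\|\alpha(\xi)-a_R(x)\|\leq\gamma$ and $\|\beta(\xi)-b_R(x)\|\leq\gamma$. Therefore
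\[
\rank(\alpha(\xi)-2\eps-\gamma)_++\tfrac12\dim P\leq\rank(\beta(\xi)-3\eta+\gamma)_+ .
\]
Using \ref{toms} and \ref{cuntz}, we obtain
\[
(a_R-3\eps)_+\precsim(\alpha\circ\nu-2\eps-\gamma)_+\precsim(\beta\circ\nu-3\eta+\gamma)_+\precsim(b_R-2\eta)_+.\qedhere
\]
\end{proof}

\begin{theorem}\label{comparison}
Let $s>\frac12\mdim(X,G)$. If $a,b\in A_+$ satisfy $d_\mu(a)+s\leq d_\mu(b)$ for all $\mu\in\CM$, then $a\precsim b$.
\end{theorem}
\begin{proof}
\emph{Step 1: We may assume that $0$ is not isolated in the spectrum of $b$.} Otherwise we may take $b$ to be a non-zero projection. It is subequivalent to $(cc^*-\frac12)_+$ for some $c\in\CA$, so $d_\mu(b)$ is bounded in $\mu$. The algebra $bAb$ is unital, simple and infinite dimensional. For each $n$, it therefore contains $n$ orthogonal and mutually Cuntz equivalent positive elements with spectrum $[0,1]$ (see \cite[Section 2]{Phi}). If $v$ is one of them, then $b-v\leq b$ has spectrum $[0,1]$ and $d_\mu(b-v)\geq(1-\frac1n)d_\mu(b)$. For large $n$, we can replace $b$ by $b-v$ after decreasing $s$ slightly.

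\emph{Step 2: Approximation.} Fix $\eps>0$ and $s'$ with $\frac12\mdim(X,G)<s'<s$. It suffices to show that $(a-5\eps)_+\precsim b$. Choose $a'=cc^*$ with $c\in\CA$ and $\|a-a'\|<\eps$. Let $f_1\colon[0,\infty)\to[0,1]$ be continuous, zero on $[0,\eps]$ and one on $[2\eps,\infty)$. Then $\tau_\mu(f_1(a'))\leq d_\mu(a)$, and the left side is finite and continuous in $\mu$ by \ref{szego}.

As $\eta\to0$, the lower semicontinuous functions $\mu\mapsto d_\mu((b-5\eta)_+)$ increase to $d_\mu(b)$. Since $\CM$ is compact, there is $\eta>0$ with
\[
\tau_\mu(f_1(a'))+s'<d_\mu((b-5\eta)_+)\quad\text{for all }\mu\in\CM.
\]
Choose $b'=c'c'^*$ with $c'\in\CA$ and $\|b-b'\|<\eta$. Let $f_2\colon[0,\infty)\to[0,1]$ be continuous, zero on $[0,3\eta]$ and one on $[4\eta,\infty)$. Then
\begin{equation}\label{gap}
\tau_\mu(f_1(a'))+s'<\tau_\mu(f_2(b'))\quad\text{for all }\mu\in\CM.
\end{equation}
Apply to $b$ a non-negative continuous function that is non-zero exactly on $(0,\eta)$, and call the result $b_0$. By Step 1, we have $b_0\neq0$. Furthermore,
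\begin{equation}\label{reserve}
(b'-2\eta)_+\oplus b_0\precsim(b-\eta)_+\oplus b_0\precsim b.
\end{equation}

\emph{Step 3: Choice of the tower.} In \ref{compression}, let $\ell$ be a bound for the propagation of $a'$ and $b'$. Both sides of \eqref{gap} are continuous, so the inequality holds with a uniform gap. As $R\to\infty$, all weak$^*$ limits of orbit averages over $p^{-1}(Q_R)$ lie in $\CM$. Hence \ref{szego} gives
\[
\Tr f_1(a'_R(x))+s'R^d\leq\Tr f_2(b'_R(x))
\]
for all $x$ and all large $R$. This implies the hypothesis of \ref{cubes}. So for large $R$,
\begin{equation}\label{oncube}
(a'_R-3\eps)_+\precsim(b'_R-2\eta)_+ .
\end{equation}
Let $\delta$ be given by \ref{absorption} for $c$, $\eps$ and $b_0$. Put $\lambda=\ell+2$, and fix $R>2\lambda$ such that \eqref{oncube} holds and $(1-2\lambda/R)^d>1-\delta/2$. By \ref{tower}, there is an $R$-tower whose set $D$ has measure greater than $1-\delta$ for all $\mu$. Define a $K$-invariant function $\kappa\in C(X,[0,1])$ by
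\[
\kappa(x)=\sum_{g\in P(x)}\sum_j\theta_j(gx)^{1/2}\,\chi_R(\bar g^{-1}(0)-j).
\]
Then $\pi_x(\kappa)=\sum_{g,j}\theta_j(gx)^{1/2}(\chi_R)^{jg}$. The supports of these summands are more than $\ell$ apart, so
\[
\kappa a'\kappa=\Theta(a'_R)\quad\text{and}\quad\kappa b'\kappa=\Theta(b'_R).
\]

\emph{Step 4: The tower part.} Put $v=\Theta((b'_R-2\eta)_+)$. As the weights are at most one, \eqref{oncube} yields
\[
(\kappa a'\kappa-3\eps)_+\leq\Theta((a'_R-3\eps)_+)\precsim v.
\]
Since $\chi_R^2\leq1$, we have
\[
(b'_R-2\eta)_+\,(b'_R-2\eta\chi_R^2)\,(b'_R-2\eta)_+\geq(b'_R-2\eta)_+^3 .
\]
Applying this on each cube gives
\[
v^3\leq v\kappa(b'-2\eta)\kappa v\leq v\kappa(b'-2\eta)_+\kappa v.
\]
Hence $(\kappa a'\kappa-3\eps)_+\precsim(b'-2\eta)_+$.

\emph{Step 5: The remainder.} Suppose that $x+t\in D$ for some $t\in B_1$. Then $B_{\ell+1}$ lies in a cube at $x$ of weight one, so $\kappa(x)=1$. Thus \ref{absorption} applies to $f=1-\kappa^2$ and $Y=X\setminus D$. Using $c^*c=c^*\kappa^2c+c^*fc$, together with \ref{cuntz} and \eqref{reserve}, we conclude that
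\begin{align*}
(a-5\eps)_+\precsim(c^*c-4\eps)_+&\precsim(\kappa a'\kappa-3\eps)_+\oplus(c^*fc-\eps)_+\\
&\precsim(b'-2\eta)_+\oplus b_0\precsim b.\qedhere
\end{align*}
\end{proof}

\section{Approximately central cones}
\noindent
In this section, we fix $n\geq1$, a finite set $\mathcal F\subset\CA$ and an element $c\in\CA$. Let $\ell$ be a bound for the propagation of all these elements, and let $C$ be the constant in \eqref{localtrace} for $c$. We first construct a cone on a single cube of a single orbit, and then use mean dimension zero to make it depend continuously on the point.

\begin{defi}
A cone $\phi\colon M_n\to\CK(H)$ is \emph{$(R,\gamma)$-good at $x\in X$} if
\begin{itemize}
\item[(1)] its values are supported in $\{t\mid\dist(t,\IR^d\setminus Q_R)>\ell\}$;
\item[(2)] $\|[\phi(m),\pi_x(a)]\|<\gamma$ for all $a\in\mathcal F$ and all contractions $m\in M_n$;
\item[(3)] $\Tr\bigl(\pi_x(c)^*(1_{Q_R}-\phi(1))\pi_x(c)\bigr)<\gamma R^d$.
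\end{itemize}
\end{defi}

For a fixed cone, these are open conditions on $x$. By (1), the commutators in (2) and the operator $\pi_x(c)^*\phi(1)\pi_x(c)$ are supported in $Q_R$.

The next proof obtains matrix units by matching tiles that carry nearly the same pattern. This idea is familiar from the theory of almost finite actions (see \cite{Kerr}).

\begin{lemma}\label{localcone}
For every $\gamma>0$ there is $M>0$ such that every $x\in X$ admits an $(M,\gamma)$-good cone.
\end{lemma}
\begin{proof}
Put $\beta=\gamma/7$. By the Schur test, there is $r>0$ such that $\|[f,\pi_x(a)]\|\leq\beta$ for all $x$, all $a\in\mathcal F$ and all $\frac1r$-Lipschitz functions $f\colon\IR^d\to[0,1]$. Choose $N$ with $2d(\ell+r)C\leq\beta N$, and let
\[
f(t)=\min\bigl(1,\tfrac1r(\dist(t,\IR^d\setminus Q_N)-\ell)_+\bigr).
\]
Write $\hat a(x)=1_{Q_N}\pi_x(a)1_{Q_N}$. By compactness of $X$, there is a finite rank projection $q\leq1_{Q_N}$ such that
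\[
\|(1-q)\hat a(x)\|\leq\beta,\quad\|\hat a(x)(1-q)\|\leq\beta,\quad\|(1-q)f\pi_x(c)\|_2^2\leq\beta N^d
\]
for all $x$ and all $a\in\mathcal F$. Put $v=fqf$. Then $v\pi_x(a)=v\hat a(x)$ and $\pi_x(a)v=\hat a(x)v$, and both operators are within $2\beta$ of $f\hat a(x)f$. Hence $\|[v,\hat a(x)]\|\leq4\beta$. From $1_{Q_N}-v=(1_{Q_N}-f^2)+f(1-q)f$ and \eqref{localtrace}, we get
\begin{equation}\label{defect}
\Tr\bigl(\pi_x(c)^*(1_{Q_N}-v)\pi_x(c)\bigr)\leq2\beta N^d.
\end{equation}

Partition $X$ into finitely many sets $X_1,\dots,X_L$ on which every $\hat a$ for $a\in\mathcal F$ varies by at most $\beta$. Let $M$ be a multiple of $N$ with $nLCN^d\leq\beta M^d$. Given $x$, sort the points $j\in N\IZ^d\cap[0,M)^d$ according to the set $X_l$ that contains $x+j$. Within each class, form disjoint $n$-tuples $(j_1,\dots,j_n)$, so that fewer than $nL$ points remain in total. Define
\[
\phi(m)=\sum_{(j_1,\dots,j_n)}\ \sum_{i,i'=1}^nm_{ii'}\,U_{j_i}vU_{j_{i'}}^* .
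\]
On the $n$ cubes of one tuple, identified by translation, $\phi(m)$ is $m\otimes v$. So $\phi$ is a cone, and it satisfies (1). The commutator with $\pi_x(a)$ is the orthogonal sum over all tuples of
\[
\bigl[m\otimes v,\ \diag(\hat a(x+j_1),\dots,\hat a(x+j_n))\bigr].
\]
The diagonal matrix is within $\beta$ of $1_n\otimes\hat a(x+j_1)$, so the norm is at most $6\beta\|m\|$. By \eqref{defect} and \eqref{localtrace}, the trace in (3) is at most $2\beta M^d+nLCN^d\leq3\beta M^d$.
\end{proof}

The next step rests on Lindenstrauss's principle that choices depending on few parameters can be arranged to have few simultaneous ties (see \cite{Lin}).

\begin{lemma}\label{conefamily}
Suppose that $\mdim(X,G)=0$. For every $\gamma>0$, there is $R>0$ and a norm continuous family $(\phi_x)_{x\in X}$ of cones such that $\phi_x$ is $(R,\gamma)$-good at $x$.
\end{lemma}
\begin{proof}
Put $\beta=\gamma/(2+C)$. By \ref{localcone} and compactness, there is $M$ and a finite open cover of $X$ such that on each member, one fixed cone is $(M,\beta)$-good at all points. Let $\eps_0$ be a Lebesgue number of this cover. As the mean dimension vanishes, there is a multiple $R$ of $M$ and an open cover $O_1,\dots,O_I$ by sets of $\varrho_R$-diameter less than $\eps_0$, whose multiplicity $W$ is at most $\beta(R/M)^d$. Let $J=M\IZ^d\cap[0,R)^d$. For each $i$ and each $j\in J$, we can choose a cone $\phi_{i,j}$ that is $(M,\beta)$-good at all points of $O_i+j$.

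Let $(\xi_i)$ be a partition of unity subordinate to $(O_i)$. Put $\Sigma_i=\xi_1+\dots+\xi_i$ and $\Sigma_0=0$. Choose $\eta>0$ and numbers $t_j\in(\eta,1-\eta)$ for $j\in J$ with mutual distances greater than $2\eta$. Define
\[
\omega_{i,j}=\min\bigl(1,\ \eta^{-1}(t_j-\Sigma_{i-1})_+,\ \eta^{-1}(\Sigma_i-t_j)_+\bigr),\qquad
\phi_x(m)=\sum_{i,j}\omega_{i,j}(x)\,\phi_{i,j}(m)^j .
\]
For given $x$ and $j$, at most one $i$ has $\omega_{i,j}(x)>0$, and in that case $x\in O_i$. So $\phi_x$ is an orthogonal sum of cones, one in each cube $j+Q_M$. It satisfies (1) and (2), and it is continuous in $x$.

We have $\sum_i\omega_{i,j}(x)=1$ unless some $\Sigma_i(x)$ is within $\eta$ of $t_j$. At most $W$ of the numbers $\xi_i(x)$ are non-zero, so the $\Sigma_i(x)$ take fewer than $W$ values in $(0,1)$. Each of these values is within $\eta$ of at most one $t_j$. Hence there are fewer than $W$ exceptional $j$, and the trace in (3) is at most
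\[
\beta R^d+WCM^d\leq(1+C)\beta R^d<\gamma R^d.\qedhere
\]
\end{proof}

\begin{prop}\label{globalcone}
Suppose that $\mdim(X,G)=0$. For every $\eps>0$, there is a cone $\phi\colon M_n\to A$ such that
\[
\|[\phi(m),a]\|<\eps\quad\text{and}\quad\tau_\mu\bigl(c^*(1-\phi(1))c\bigr)<\eps
\]
for all $a\in\mathcal F$, all contractions $m\in M_n$ and all $\mu\in\CM$.
\end{prop}
\begin{proof}
Put $\gamma=\eps/(2+C)$, and take $R$ and $(\phi_x)$ from \ref{conefamily}. Choose an $R$-tower by \ref{tower} for $\lambda=0$ and this $\gamma$. Then $\phi(m)=\Theta(x\mapsto\phi_x(m))$ defines a cone. The operator $\pi_x([\phi(m),a])$ is the sum of the operators
\[
\theta_j(gx)\,[\phi_{jgx}(m),\pi_{jgx}(a)]^{jg}.
\]
They are supported in disjoint cubes, so the norm of the sum is at most $\gamma$.

Let $E_r(x)$ be the union of the cubes at $x$ that have weight one and lie in $B_r$. Applying (1) and (3) on each of them, we get
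\begin{align*}
\Tr\bigl(1_{B_r}\pi_x(c^*\phi(1)c)1_{B_r}\bigr)&\geq\Tr\bigl(1_{E_r(x)}\pi_x(cc^*)1_{E_r(x)}\bigr)-\gamma|B_r|\\
&\geq\Tr\bigl(1_{B_r}\pi_x(cc^*)1_{B_r}\bigr)-C|B_r\setminus E_r(x)|-\gamma|B_r|.
\end{align*}
The set $E_r(x)$ contains every $t\in B_{r-R\sqrt d}$ with $x+t\in D$, and $\mu(D)>1-\gamma$. We integrate over $x$, divide by $|B_r|$ and let $r\to\infty$. By \eqref{trace}, this gives
\[
\tau_\mu(c^*\phi(1)c)\geq\tau_\mu(cc^*)-(1+C)\gamma>\tau_\mu(c^*c)-\eps.\qedhere
\]
\end{proof}

\section{Conclusion and further remarks}
\noindent
Part (1) of the theorem in the introduction is \ref{comparison}. For part (2), we use the non-unital form of a criterion of Hirshberg and Orovitz \cite{HO}. Its hypothesis is the notion of tracial $\CZ$-absorption from \cite{AGJP}.

\begin{theorem}[see \cite{CLS}]\label{criterion}
Let $B\neq\IC$ be a separable, simple, nuclear \cstar-algebra. Suppose that for every finite set $\mathcal F\subset B$, all $a,b\in B_+$ with $b\neq0$, every $\eps>0$ and every $n$, there is a cone $\phi\colon M_n\to B$ such that
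\[
(a^2-a\phi(1)a-\eps)_+\precsim b
\]
and $\|[\phi(m),z]\|<\eps$ for all $z\in\mathcal F$ and all contractions $m\in M_n$. Then $B$ is $\CZ$-stable.
\end{theorem}

\begin{theorem}\label{main}
Let $G=\IR^d\rtimes K$ act freely and minimally on a compact metric space $X$, with $\mdim(X,G)=0$. Then $C(X)\rtimes G$ is $\CZ$-stable and has nuclear dimension at most one.
\end{theorem}
\begin{proof}
We verify the hypothesis of \ref{criterion} for $A$. By density, we may assume that $\mathcal F\subset\CA$. Choose $c\in\CA$ so close to $a$ that $\|ava-c^*vc\|\leq\eps/2$ for all contractions $v\in M(A)$. The function $\mu\mapsto d_\mu(b)$ is strictly positive and lower semicontinuous, so it is bounded below by $2s$ for some $s>0$.

By \ref{globalcone}, there is a cone $\phi$ with the required commutator estimates such that $r=c^*(1-\phi(1))c$ satisfies $\tau_\mu(r)<s\eps/2$ for all $\mu$. Then $d_\mu((r-\eps/2)_+)\leq s$ for all $\mu$, and \ref{comparison} gives
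\[
(a^2-a\phi(1)a-\eps)_+\precsim(r-\eps/2)_+\precsim b.
\]
So $A$ is $\CZ$-stable. This property is invariant under stable isomorphism of separable \cstar-algebras (see \cite{TW}), so it passes to $C(X)\rtimes G$. Finally, separable, simple, nuclear, $\CZ$-stable \cstar-algebras have nuclear dimension at most one (see \cite{CETWW,CE}).
\end{proof}

These crossed products satisfy the UCT by \cite{Tu}, so they meet all the hypotheses of the classification theory. We record two situations in which the assumption on mean dimension is automatic.

\begin{cor}
Let $\IR^d$ act freely and minimally on a compact metric space $X$. If the action has finite topological entropy or is uniquely ergodic, then $C(X)\rtimes\IR^d$ is $\CZ$-stable.
\end{cor}
\begin{proof}
A free $\IZ^d$-action has mean dimension zero if it has finite entropy or is uniquely ergodic (see \cite{LW,Coo}). In the first case we restrict to $\IZ^d$ and apply \ref{main}.

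In the second case, the invariant measure $\mu$ has only countably many eigenvalues. So there is $t>0$ such that $\mu$ is ergodic for $t\IZ^d$. Any $t\IZ^d$-invariant probability measure has average $\mu$ over $\IR^d/t\IZ^d$, and hence equals $\mu$ by extremality. Thus the $t\IZ^d$-action has mean dimension zero. Its mean dimension is $t^d\mdim(X,\IR^d)$, so \ref{main} applies again.
\end{proof}

The next statement is the analogue of a result of \cite{EN} for pairs of minimal homeomorphisms.

\begin{cor}
For $i=1,2$, let $G_i=\IR^{d_i}\rtimes K_i$ with $d_i\geq1$ act freely and minimally on a compact metric space $X_i$. Then $(C(X_1)\rtimes G_1)\otimes(C(X_2)\rtimes G_2)$ is $\CZ$-stable, whatever the two mean dimensions are.
\end{cor}
\begin{proof}
The tensor product is the crossed product of the free minimal action of $G_1\times G_2$ on $X_1\times X_2$. The least order of a refinement is subadditive under joins of open covers (see \cite{LW}). For fixed $\eps$, the number $W(\eps,R)$ of the product action is therefore $O(R^{d_1}+R^{d_2})$, which is $o(R^{d_1+d_2})$. Now apply \ref{main}.
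\end{proof}

\begin{rem}
Some restriction on the action is needed in \ref{main}. The suspension flow of a minimal homeomorphism has a crossed product that is stably isomorphic to that of the homeomorphism. So the examples of \cite{GK} give free minimal flows whose crossed products are not $\CZ$-stable.
\end{rem}

We close with two questions that our methods do not answer.

\begin{question}
Theorem \ref{comparison} is only one half of the Phillips--Toms formula. Is $\frac12\mdim(X,G)$ the optimal constant for every free minimal action of $G=\IR^d\rtimes K$? For suspensions of minimal homeomorphisms, this is the content of \cite{OAI}.
\end{question}

\begin{question}
Does \ref{main} hold for all non-compact connected Lie groups of polynomial growth, for instance the real Heisenberg group? Lemmas \ref{contraction} and \ref{fat} both use that differences of squared Euclidean distances are affine, and we know of no substitute for this in the nilpotent case.
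\end{question}

\end{document}
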